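\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}
\numberwithin{equation}{section}

\def\Flb{\overline{\mathbb F}_\ell}
\def\Zlb{\overline{\mathbb Z}_\ell}
\def\Qlb{\overline{\mathbb Q}_\ell}
\def\Gm{\mathbb G_m}
\def\Ga{\mathbb G_a}
\def\A{\mathbb A}
\def\SL{\mathrm{SL}}
\def\DD{\mathrm D}
\def\pD{{}^p\mathrm D}
\def\RG{\mathrm{R\Gamma}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\End{\mathrm{End}}
\def\Tr{\mathrm{Tr}}
\def\Ind{\mathrm{Ind}}
\def\Spr{\mathrm{Spr}}
\def\ch{\mathrm{ch}}
\def\Wh{\mathrm{Wh}}
\def\sgn{\mathrm{sgn}}
\def\pr{\mathrm{pr}}
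\def\id{\mathrm{id}}
\def\Lpsi{\mathcal L_\psi}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\cW{\mathcal W}
\def\cR{\mathcal R}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cN{\mathcal N}

\title{Parabolic Kazhdan-Laumon sheaves and Deligne-Lusztig representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract.} We extend the sheaves of Kazhdan and Laumon from Borel subgroups to arbitrary parabolic subgroups of a reductive group, and prove that the new sheaves compute the cohomology of the parabolic Deligne-Lusztig varieties. As an application we prove the conjecture of Bonnaf\'e and Rouquier that the Deligne-Lusztig restriction of a Gelfand-Graev module to any Levi subgroup is a shifted Gelfand-Graev module.

\bigskip

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, and let $F$ be an endomorphism of $G$, some power of which is a Frobenius. Fix an $F$-stable Borel pair $B=TU$, with Weyl group $W$ and simple roots $\Delta$, and a ring $\Lambda\in\{\Flb,\Zlb,\Qlb\}$ with $\ell\ne p$. An element $w\in W$ gives rise to a Deligne-Lusztig variety $Y(w)\subset G/U$ \cite{DL}. It also gives rise to a complex $K_w^\circ$ on $U\backslash G/U$, the kernel of the generalized Fourier transform of Kazhdan and Laumon \cite{KL}. The use of these kernels to construct representations of $G^F$ was developed in \cite{BP} and \cite{MF}.

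A direct link between the two objects was found by Eteve \cite[Theorem 1.1]{Et}. For $F$ a Frobenius and $a(g,h)=g^{-1}h$, he proved that
\begin{equation}\label{eqEteve}
\RG_c(G/U,(\id\times F)^*a^*K_w^\circ)\simeq\RG(Y(w),\Lambda)[\ell(w)].
\end{equation}
From this he recovered the theorem of Dudas \cite{Dud} on the Deligne-Lusztig restriction of a Gelfand-Graev module to a maximal torus.

Deligne-Lusztig varieties exist for every parabolic subgroup with an $F$-stable Levi factor. Up to conjugacy, such a datum is given by $J\subset\Delta$ and $w\in W$ with $wF(J)=J$. Let $P=LV$ be the standard parabolic subgroup of type $J$, let $W_L$ be the Weyl group of $L$, let $\dot w$ be the Tits lift of $w$, and put $F_w=\mathrm{Ad}(\dot w)\circ F$. The variety
\[
Y(J,w)=\{gV\in G/V : g^{-1}F(g)\in V\dot wF(V)\}
\]
is smooth of dimension $\ell(w)$, and $G^F\times L^{F_w}$ acts on it. Our main result extends \eqref{eqEteve} to all these varieties.

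\begin{thm}[Proposition \ref{propHoro} and Theorem \ref{thmMain}]\label{introMain}
Assume that $|W_L|$ is invertible in $\Lambda$. There is a complex $K^\circ_{J,w}$ on $V\backslash G/F(V)$, equivariant for $\dot w$-twisted conjugation by $L$, whose average over $U$ is $K_w^\circ$ up to shift, and a $G^F\times L^{F_w}$-equivariant isomorphism
\[
\RG_c(G/V,(\id\times F)^*a^*K^\circ_{J,w})\simeq\RG(Y(J,w),\Lambda)[\ell(w)].
\]
\end{thm}

For $J=\emptyset$ the hypothesis is empty and this is \eqref{eqEteve}. The construction of $K_{J,w}^\circ$ does not involve $F$. Over $\Qlb$ it is, up to shift, the intermediate extension of a $\gamma$-sheaf of Braverman and Kazhdan \cite{BK}. The idea of building parabolic Kazhdan-Laumon kernels from $\gamma$-sheaves is due to Slipper \cite{Sl}, whose proposal is conjectural in general. We do not address his gluing conjecture.

We have not removed the hypothesis on $\Lambda$ from Theorem \ref{introMain}. For arbitrary $\Lambda$ we prove a variant in which a Springer sheaf appears on the right hand side (Proposition \ref{propMain}). This variant is enough to obtain the following application with no hypothesis at all.

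Let $\bar U$ be opposite to $U$. Let $\theta$ be a regular character of $\bar U^F$, with idempotent $e_\theta$. In Section \ref{secBR} we attach to $\theta$, by an explicit formula, a regular character $\theta_L$ of $(\bar U\cap L)^{F_w}$.

\begin{thm}[Theorem \ref{thmBR}]\label{introBR}
For every $\Lambda$ there are $L^{F_w}$-equivariant isomorphisms
\[
e_\theta\RG(Y(J,w),\Lambda)\simeq e_{\theta_L}\Lambda[L^{F_w}][-\ell(w)]\simeq e_\theta\RG_c(Y(J,w),\Lambda).
\]
\end{thm}

This proves Conjecture 2.3 of Bonnaf\'e and Rouquier \cite{BR}. They established it for $F$-stable $P$ and for Coxeter tori, and Dudas \cite{Dud} for all tori. The resulting identity of virtual characters is due to Digne, Lehrer and Michel when $L$ has connected centre \cite{DLM1}, and when $F$ is a Frobenius over $\mathbb F_q$ with $p$ good and $q$ large \cite{DLM2}. The second case rests on the comparison of Lusztig induction with induction of character sheaves, which has recently been extended to all $q$ in \cite{GRV}. We do not use these results, and Theorem \ref{introBR} gives the character identity for all $p$, all $q$ and any centre.

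To construct $K^\circ_{J,w}$ we induce $K_w^\circ$ along the flag variety of $L$, show that $W_L$ acts on the result, and take the sign component. Two facts then drive the proofs. After convolution with a monodromic sheaf, the induced complex becomes a $*$-extension from its open cell. On that cell, the same convolution makes the $\gamma$-sheaf isomorphic to the unit.

Testing against monodromic sheaves is the method of Gabber and Loeser \cite{GL}, and of Chen's proof \cite{Ch} of the Braverman-Kazhdan vanishing conjecture; see also \cite{BD}. On the open cell and over $\Qlb$, our Proposition \ref{propHoro} is a case of that vanishing theorem. Recovering the unit from the Springer sheaf goes back to Mirkovi\'c and Vilonen \cite{MV}. The passage from Theorem \ref{introMain} to Theorem \ref{introBR} follows the plan of \cite[\S4]{Et}.

\subsection*{Organization.}

Section \ref{secKL} constructs the parabolic sheaves. Section \ref{secDL} compares them with Deligne-Lusztig varieties. Section \ref{secBR} treats Gelfand-Graev modules.

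\subsection*{Conventions.}

Tate twists are ignored. Every complex with coefficients in $\Lambda$ comes from a finite extension of $\mathbb F_\ell$, $\mathbb Z_\ell$ or $\mathbb Q_\ell$, which we enlarge as needed. We write $\DD(X)$ for the bounded constructible derived category, $\mathbb D$ for Verdier duality, and $A(f)$ for $f^*A$. Equivariance in the notation $\DD_H(G)$ is for conjugation. A Kummer sheaf on a torus is an external product of tame rank one local systems on $\Gm$. We fix a nontrivial character $\psi$ of $\mathbb F_p$. The Artin-Schreier sheaf $\Lpsi$ is normalized so that $\Lpsi^{-1}$ is the $\psi$-isotypic part of the direct image of $\Lambda$ under $z\mapsto z^p-z$.

For $Z\subset X$ locally closed, $\DD_*(Z)\subset\DD(X)$ is the thick subcategory of $*$-extensions from $Z$. Membership in it can be tested after a smooth surjective pullback. It is compatible with external products and with proper direct images.

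Convolution is $A*A'=m_!(A\boxtimes A')$, for $m$ the multiplication of $G$. Complexes on closed subgroups are viewed on $G$, and $gA$, $Ag$ denote translates. For $H\subset G$ connected and unipotent, put $\delta_H=\Lambda_H[2\dim H]$. Then $\delta_H*-$ is left adjoint to the inclusion of the full subcategory of left $H$-equivariant complexes. The unit is $\delta_1$.

We fix a pinning $(\xi_\alpha:\SL_2\to G)_{\alpha\in\Delta}$. With $y_\alpha(z)=\xi_\alpha\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$, we require $F(y_\alpha(z))=y_{F\alpha}(z^{q_\alpha})$ for some powers $q_\alpha$ of $p$. The lifts $\dot x$ of $x\in W$ are the products of the $\dot s_\alpha=\xi_\alpha\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ along reduced words. If $\alpha$ and $x\alpha$ are both simple, then $\mathrm{Ad}(\dot x)\xi_\alpha=\xi_{x\alpha}$ \cite[9.3.5]{Sp}. Hence $F_w$ preserves the pinning of $L$. Let $\chi:\bar U\to\prod_\Delta\Ga\to\Ga$ be the sum of the coordinates $y_\alpha^{-1}$. We put $d=\dim U$ and $\cW=\Lpsi(\chi)[2d]$, so that $\cW*\cW=\cW$.

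Finally, put $r=\ell(w)$, $B_L=B\cap L$, $U_L=U\cap L$, $N=\dim U_L$ and $V'=F_w(V)$. A subscript or superscript $L$ indicates that a construction is made in $L$. The element $w$ is the shortest one in $W_Lw=wW_{F(L)}$.

\section{Parabolic Kazhdan-Laumon sheaves}\label{secKL}

\subsection*{The Borel case.}

Let $c:\SL_2\to\A^1$ be the lower left entry. For $s=s_\alpha$, and for a fixed reduced word $w=s_1\cdots s_r$, put
\[
K_s=\xi_{\alpha,!}\Lpsi(c)[4]*\delta_U,\qquad K_w=\delta_U*K_{s_1}*\cdots*K_{s_r}.
\]
Then $K_w[-2d]$ is the pullback to $G$ of the Kazhdan-Laumon sheaf $K_w^\circ$. (The additive character in \cite{Et} is inverse to ours.) Kazhdan and Laumon proved that the $!$-convolution and the $*$-convolution along a reduced word agree \cite{KL}; see \cite[Proposition 2.11 and Remark 2.13]{Et} for general $\Lambda$. If $K_w^-$ is defined using $\psi^{-1}$, this gives
\begin{equation}\label{eqDual}
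\mathbb D(K_w[-d])\simeq K_w^-[-d].
\end{equation}

For $x\in W$ and a root $\beta$, put
\[
R_x=\delta_U*\dot x\delta_U[-\ell(x)],\quad R'_x=\delta_U*\dot x^{-1}\delta_U[-\ell(x)],\quad \gamma_\beta^\pm=\beta^\vee_!\Lpsi^{\pm1}[1],\quad\Lambda_\beta=\beta^\vee_!\Lambda .
\]
Thus $R_x=\Lambda_{U\dot xU}[2d+\ell(x)]$. We have $R_x*R_y=R_{xy}$ when lengths add, and $R_x*A=x(A)*R_x$ for $A\in\DD(T)$.

\begin{lem}\label{lemRank1}
Let $s=s_\alpha$. The complex $K_s$ is $U$-equivariant on both sides, and equivariant for $g\mapsto tg\,s(t)^{-1}$, $t\in T$. Moreover:
\begin{enumerate}
\item There is a triangle $\gamma^+_{-\alpha}*R_s\to K_s\to\Lambda_\alpha[2]*\delta_U$.
\item $R_s*K_s\simeq\gamma_\alpha^-*\delta_U$.
\item $\cW*K_s\simeq\cW*\delta_U$, \ $\cW*R_s\simeq\cW*\gamma^-_{-\alpha}*\delta_U$, \ and $\cW*R'_s\simeq\cW*\gamma^+_{-\alpha}*\delta_U$.
\item $K_s*\kappa\in\DD_*(BsB)$ for every Kummer sheaf $\kappa$ on $T$.
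\end{enumerate}
\end{lem}

\begin{proof}
The function $c$ is invariant under the corresponding actions on $\SL_2$, which gives the equivariance. The functor $\xi_{\alpha,!}$ is monoidal, so for (1)--(3) we may take $G=\SL_2$.

Part (1) is the decomposition into $c\neq0$ and $c=0$, since $c(\alpha^\vee(z)\dot s)=z^{-1}$.

For (2), we have $c\left(\dot s^{-1}\left(\begin{smallmatrix}1&-b\\0&1\end{smallmatrix}\right)g\right)=bg_{21}-g_{11}$. Integrating $\Lpsi$ of this function over $b$ gives $\Lpsi(-g_{11})$ on the locus $g_{21}=0$, and zero elsewhere.

In (3), all the complexes vanish off $\bar UTU$, because $\bar U$ acts trivially on the complement of this cell in $G/U$. So they are determined by their restrictions to $T$. We have $c(y_\alpha(-b)\alpha^\vee(z))=-bz$. For $K_s$ we integrate $\Lpsi(b(1-z))$ over $b$, which forces $z=1$. For $R_s$ and $R'_s$ we evaluate $\Lpsi(b)$ at $b=-1/z$ and $b=1/z$.

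For (4), pull back along the smooth surjection $\SL_2\times B\to\overline{BsB}$. Up to shift we obtain $c^*A\boxtimes\kappa$, where $A$ is the Fourier transform of the extension by zero of a Kummer sheaf on $\Gm$. The complex $A$ is monodromic, so its costalk at $0$ is $\RG_c(\A^1,A)$. This vanishes by Fourier inversion.
\end{proof}

\begin{lem}\label{lemExact}
Let $\Lambda$ be a field. On $\DD(T)$, convolution with $\gamma^\pm_\beta$ is perverse t-exact, and convolution with $\Lambda_\beta[2]$ is right t-exact.
\end{lem}

\begin{proof}
Pull back along $T\times\Gm\to T$, $(t,z)\mapsto t\beta^\vee(z)$. The first functor becomes the composite of $z\mapsto z^{-1}$, extension by zero to $T\times\A^1$, Fourier transform in $z$, and restriction to $T\times\Gm$. Each of these is t-exact. The second assertion holds because the fibres of $T\times\Gm\to T$ are curves.
\end{proof}

Let $\Psi=\{\beta<0:w^{-1}\beta>0\}$. Let $\gamma$ be the convolution of the $\gamma_\beta^+$ for $\beta\in\Psi$. By Lemma \ref{lemRank1}(1), the restriction of $K_w$ to $BwB$ is $\gamma*R_w$.

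\begin{lem}\label{lemStalk}
Let $\Lambda$ be a field. If $\ell(xw)=\ell(x)+r$, the restriction of $R_x*K_w[-d]$ to the complement of $BxwB$ lies in $\pD^{\le-1}$. If $\ell(wx)=r+\ell(x)$, the same holds for $K_w*R_x[-d]$ and $BwxB$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the class of iterated extensions of objects $A*R_v$ with $A\in\pD^{\le-1}(T)$ and $v\in W$. Then $\mathcal C[-d]\subset\pD^{\le-1}$.

Let $s=s_\alpha$. If $vs>v$, Lemma \ref{lemRank1} gives a triangle
\[
\gamma^+_{-v\alpha}*R_{vs}\to R_v*K_s\to\Lambda_{v\alpha}[2]*R_v .
\]
If $vs<v$, it gives $R_v*K_s\simeq\gamma^-_{vs\alpha}*R_{vs}$. By Lemma \ref{lemExact}, it follows that $\mathcal C*K_s\subset\mathcal C$.

The complex $\Lambda_\beta[2]$ sits in perverse degree $-1$. So induction along the reduced word gives a triangle $x(\gamma)*R_{xw}\to R_x*K_w\to C$ with $C\in\mathcal C$. This proves the first claim. The second follows by applying $g\mapsto g^{-1}$.
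\end{proof}

\begin{lem}\label{lemProper}
Let $Z_1,Z_2,Z\subset G$ be locally closed, with $Z_1B=Z_1$, $BZ_2=Z_2$ and $Z_1Z_2\subset Z$. Let $\kappa$ be a Kummer sheaf on $T$. Suppose that $A'\in\DD_*(Z_2)$ is left $(B,\kappa)$-equivariant, and that $A*\kappa*\delta_U\in\DD_*(Z_1)$. Then $A*A'\in\DD_*(Z)$.
\end{lem}

\begin{proof}
The convolution is the direct image of $A(g)\otimes A'(g^{-1}z)$ along $G\times G\to G/B\times G\to G$. Let $C$ be the direct image on $G/B\times G$. Its pullback along the smooth surjection $(g,y)\mapsto(gB,gy)$ is $(A*\kappa*\delta_U)\boxtimes A'$ up to shift. So $C$ is a $*$-extension from the image of $Z_1\times Z_2$. The remaining projection is proper.
\end{proof}

\subsection*{The open cell.}

It is convenient to translate by $\dot w^{-1}$. Put
\[
\cK=K_w\dot w^{-1}\in\DD_{B_L}(G),\qquad\Omega=VLV' .
\]
The complex $\cK$ is left $U_LV$-equivariant and right $U_LV'$-equivariant, and it is supported on $\overline\Omega$. The projection $\pr:\Omega\to L$ is a bundle of affine spaces. We put $I(A)=\pr^*A[2\dim V+r]$ for $A \in \DD(L)$. The functor $I$ commutes with convolution by $\DD(L)$ on both sides. Since $w$ is the shortest element of its double coset,
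\begin{equation}\label{eqOpen}
\cK|_\Omega\simeq I(\gamma*\delta_{U_L}).
\end{equation}

The set $\Psi$ consists of the roots of $V'$ that are not roots of $V$, so $W_L$ permutes it. Write $\gamma=\rho_!(\Lpsi[1]^{\boxtimes\Psi})$, where $\rho=\prod\beta^\vee:\Gm^\Psi\to T$. Permuting the factors, with the usual signs, makes $\gamma$ a $W_L$-equivariant complex.

\begin{lem}\label{lemStar}
For $A,A'\in\DD(L)$ and a Kummer sheaf $\kappa$ on $T$, we have $A*\cK*\kappa*A'\in\DD_*(\Omega)$.
\end{lem}

\begin{proof}
Lemmas \ref{lemRank1}(4) and \ref{lemProper} give $K_w*\kappa\in\DD_*(BwB)$ by induction along the word. So $\cK*\kappa\in\DD_*(\Omega)$. This complex is left $(B,\kappa)$-equivariant and right $(B_LV',\kappa)$-equivariant. Apply Lemma \ref{lemProper} on the left with the closed subset $P$. Then apply its mirror image on the right, with the Borel subgroup $B_LV'$ and the closed subset $LV'$.
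\end{proof}

\subsection*{Induction.}

Let $\cB=L/B_L$. For $A\in\DD_{B_L}(G)$, let $\tilde A$ be the complex on $\cB\times G$ whose fibre at $mB_L$ is $mAm^{-1}$. Let $\ch(A)\in\DD_L(G)$ be its direct image to $G$. Restriction to the base point of $\cB$ gives a map $\epsilon:\ch(A)\to A$.

\begin{lem}\label{lemMackey}
Let $A$ be $U_L$-equivariant on both sides. Then $\ch(A)*\delta_{U_L}$ is, functorially in $A$, an iterated extension of the complexes $R^L_x*A*R'^L_x$ for $x\in W_L$.
\end{lem}

\begin{proof}
The Bruhat cell of $x$ consists of the points $u\dot xB_L$, with $u$ in a subgroup $U_x\subset U_L$ of dimension $\ell(x)$. It contributes $\Lambda_{U_x}*\dot xA\dot x^{-1}*\delta_{U_L}$. This equals $\delta_{U_L}*\dot xA\dot x^{-1}*\delta_{U_L}[-2\ell(x)]$.
\end{proof}

For $A\in\DD(T)$ put $\Ind(A)=\ch(A*\delta_{U_L})\in\DD_L(L)$, and put $\Spr=\Ind(\delta_1)$. If $\mu:\tilde L\to L\times T$ is the Grothendieck-Springer map, then
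\[
\Ind(A)=\pr_{1,!}(\mu_!\Lambda\otimes\pr_2^*A)[2N].
\]
The map $\mu$ is small and birational onto its image, and this image is stable under $W_L$ acting on $T$. So $\mu_!\Lambda$ is a shifted intermediate extension of the constant sheaf, and is $W_L$-equivariant. Hence $W_L$ acts on $\Ind(A)$, functorially, whenever $A$ is $W_L$-equivariant.

The Springer sheaf $\Spr$ is perverse. The module $\Hom(\delta_1,\Spr)=H^0(\cB,\Lambda)$ is generated by the Gysin map $\eta$, and $\epsilon\eta$ is the adjunction map $\delta_1\to\delta_{U_L}$. If $|W_L|$ is invertible in $\Lambda$, then
\begin{equation}\label{eqSpr}
\eta:\delta_1\xrightarrow{\ \sim\ }\Spr^{\sgn}.
\end{equation}
Over $\Qlb$ this is part of the Springer correspondence \cite{BM}, \cite[Theorem 6.5]{Lu}. Over $\Zlb$, the summand $\Spr^\sgn$ is a torsion-free perverse sheaf. It is therefore supported at $1$ and free of rank one, and its split inclusion generates $\Hom(\delta_1,\Spr)$. The case of $\Flb$ follows by reduction.

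\subsection*{The parabolic sheaves.}

Put $\cS=\ch(\cK)$. By \eqref{eqOpen}, $\cS|_\Omega\simeq I(\Ind\gamma)$. So $W_L$ acts on $\cS|_\Omega$, and the next proposition extends this action to $\cS$.

\begin{prop}\label{propEnd}
For every $\Lambda$, restriction $\End_{\DD_L(G)}(\cS)\to\End_{\DD_L(\Omega)}(\cS|_\Omega)$ is bijective.
\end{prop}

\begin{defi}
Assume that $|W_L|$ is invertible in $\Lambda$. We put $\cK_J=\cS^\sgn$. The \emph{parabolic Kazhdan-Laumon sheaf} $K^\circ_{J,w}$ is the complex on $V\backslash G/F(V)$ whose pullback to $G$ is $\cK_J\dot w[-2\dim V]$.
\end{defi}

\begin{prop}\label{propHoro}
Assume that $|W_L|$ is invertible in $\Lambda$. Then $\epsilon$ induces an isomorphism $\cK_J*\delta_{U_L}\simeq\cK$. Equivalently, $(\cK_J\dot w)*\delta_U\simeq K_w$.
\end{prop}

\begin{rque}
The complex $\Ind(\gamma)^\sgn$ is the $\gamma$-sheaf of \cite{BK} with weights $\beta^\vee$, $\beta\in\Psi$. Over $\Qlb$, the complex $\cK$ is pure, so $\cS$ is a sum of shifted simple perverse sheaves. By Proposition \ref{propEnd}, none of them is supported off $\Omega$. As $\Ind$ is t-exact \cite{BY}, the complex $\cK_J[-\dim V]$ is the intermediate extension of its restriction to $\Omega$. This remark is not used below.
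\end{rque}

\subsection*{Proof of proposition \ref{propEnd}.}

Let $i$ be the inclusion of $\overline\Omega\setminus\Omega$, and put $\cN=i_*i^!\cK$. Then $i_*i^!\cS=\ch(\cN)$. So it suffices to show that $\RHom_{\DD_L(G)}(\cS,\ch(\cN))$ lies in degrees $\ge2$.

By adjunction this complex is $\RHom_{\DD_{B_L}(G)}(\cS,\cN)$. Put $B_x=B_L\cap\dot xB_L\dot x^{-1}$, so that $B_L/B_x\simeq\A^{\ell(x)}$. The Bruhat stratification of $\cB$ exhibits our complex as an iterated extension of the
\[
\RHom_{\DD_{B_x}(G)}(\dot x\cK\dot x^{-1},\cN[2\ell(x)]),\qquad x\in W_L .
\]
By the spectral sequence for equivariant cohomology, it suffices to bound the corresponding nonequivariant complexes $H_x$. They are perfect, so by reduction modulo the maximal ideal we may assume that $\Lambda$ is a field.

Since $\cN$ is left $U_L$-equivariant, we may replace the first argument by its convolution with $\delta_{U_L}$ on the left. This gives
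\[
H_x=\RHom(R_x^L*\cK,\ \cN\dot x[\ell(x)]).
\]
The first argument is now right $U_L$-equivariant. So we may replace the second by its right $*$-average, which is $\mathbb D(\mathbb D\cN*R_x^L)$. Put $\cK^-=K_w^-\dot w^{-1}$. By \eqref{eqDual},
\[
H_x=\RHom\Big(i^*(R_x^L*\cK)[-d],\ \mathbb D\big(i^*(\cK^-*R_x^L)[-d]\big)\Big).
\]
We have $R_x^L*\cK=(R_x*K_w)\dot w^{-1}$ and $\cK^-*R^L_x=(K_w^-*R_{w^{-1}xw})\dot w^{-1}$. Lengths add in both products, and $BxwB\dot w^{-1}\subset\Omega$. By Lemma \ref{lemStalk}, the first argument lies in $\pD^{\le-1}$ and the second in $\pD^{\ge1}$. Hence $H_x$ lies in degrees $\geq2$. \qed

\subsection*{Comparing $\gamma$ with the unit.}

Let $(X_n)$ be a uniformly bounded projective system in a bounded derived category. A compatible family of maps $X\to X_n$ is a \emph{pro-isomorphism} if it is an isomorphism of pro-objects. This means that $\varinjlim\Hom(X_n,Z)\to\Hom(X,Z)$ is bijective for all $Z$.

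Every functor preserves pro-isomorphisms. By the five lemma, they satisfy two out of three in morphisms of triangles. So the property can be checked on cohomology objects. In particular it can be checked after a surjective pullback, or after forgetting a group action.

\begin{lem}\label{lemZigzag}
Let $\Sigma$ be a finite set of Kummer sheaves on $T$. There are a uniformly bounded projective system $(E_n)$ of $W_L$-equivariant complexes on $T$, and compatible equivariant maps
\[
\gamma\longrightarrow E_n\longleftarrow\delta_1,
\]
which become pro-isomorphisms after convolution with any $\kappa\in\Sigma$.
\end{lem}

\begin{proof}
Let $\tau$ be a topological generator of the tame fundamental group of $\Gm$. Let $\kappa_\zeta$ be the Kummer sheaf on which $\tau$ acts by $\zeta$. Let $\zeta$ run through the finitely many values for which $\kappa_\zeta=(\beta^\vee)^*\kappa$ with $\kappa\in\Sigma$ and $\beta\in\Psi$. Put $f=\prod_\zeta(\tau-\zeta)$, and let $\cE_n$ be the tame local system with fibre $\Lambda[\tau]/(f^n)$.

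Let $A$ be $\Lpsi[1]$ or $\delta_1$, on $\Gm$. For a tame local system $\cE$ with free fibre, $\RG_c(A\otimes\cE^\vee)$ is free of the same rank and sits in degree $0$. For $\Lpsi$ this follows from total wildness at infinity and the Grothendieck-Ogg-Shafarevich formula. By duality, $\Hom(A,\cE[2])$ is the dual of this module, so it is exact in $\cE$.

In particular $\Hom(A,\cE_1[2])$ surjects onto each $\Hom(A,\kappa_\zeta[2])\simeq\Lambda$. The residue field of $\Lambda$ is infinite, so some $a_1:A\to\cE_1[2]$ maps to a generator for every $\zeta$. Lift it successively to maps $a_n:A\to\cE_n[2]$.

The complex $\RG_c(\cE_n[2]\otimes\kappa_\zeta^{-1})$ is given by multiplication by $\tau-\zeta$ on $\Lambda[\tau]/(f^n)$, in degrees $-1$ and $0$. Its $H^{-1}$ is spanned by $f^n/(\tau-\zeta)$, so the transition maps kill it. Its $H^0$ is $H^2_c(\Gm,\Lambda)=\Lambda$. By the choice of $a_1$, the module $H^0_c(A\otimes\kappa_\zeta^{-1})$ maps isomorphically onto this $H^0$. So $(a_n)$ becomes a pro-isomorphism after applying $\RG_c(-\otimes\kappa_\zeta^{-1})$.

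Put $E_n=\rho_!(\cE_n[2]^{\boxtimes\Psi})$, and take external powers of the maps $a_n$. These commute with permutations of the factors. For $C\in\DD(T)$ we have $C*\kappa=\RG_c(T,C\otimes\kappa^{-1})\otimes\kappa$. The K\"unneth formula finishes the proof.
\end{proof}

The following fact is standard over $\Qlb$ \cite{GL}. We include a proof that covers all $\Lambda$.

\begin{lem}\label{lemMellin}
If $A\in\DD(T)$ and $\RG_c(T,A\otimes\kappa)=0$ for all Kummer sheaves $\kappa$, then $A=0$.
\end{lem}

\begin{proof}
Kummer sheaves over $\Flb$ lift to $\Zlb$, so we may assume that $\Lambda$ is a field. Write $T=T'\times\Gm$. By induction on the rank, the direct image of $A\otimes\kappa$ to $T'$ vanishes for each Kummer sheaf $\kappa$ on $\Gm$. Restricting to fibres reduces us to $T=\Gm$.

Suppose $A\ne0$, and let $A_0$ be a simple subobject of its lowest perverse cohomology sheaf. By Artin's theorem $\RG_c$ is left t-exact, so $H^0_c(A_0\otimes\kappa)=0$ for all $\kappa$. Hence the Euler characteristic of $A_0$ is at most $0$. The Grothendieck-Ogg-Shafarevich formula then forces $A_0=\kappa[1]$ for a Kummer sheaf $\kappa$. But then $H^0_c(A_0\otimes\kappa^{-1})=H^1_c(\Gm,\Lambda)\ne0$, a contradiction.
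\end{proof}

\subsection*{Proof of proposition \ref{propHoro}.}

Apply Lemma \ref{lemMellin} to the restrictions of the cone to the cosets $gT$. It then suffices to show that
\[
\cK_J*\delta_{U_L}*\kappa\to\cK*\kappa
\]
is an isomorphism for every Kummer sheaf $\kappa$. Both sides lie in $\DD_*(\Omega)$, by Lemmas \ref{lemMackey} and \ref{lemStar}. On $\Omega$, the map is obtained by applying $I$ to the case $A=\gamma$ of
\begin{equation}\label{eqNat}
\Ind(A)^\sgn*\delta_{U_L}*\kappa\to A*\delta_{U_L}*\kappa .
\end{equation}
This map is natural in the $W_L$-equivariant complex $A$. By Lemma \ref{lemMackey}, both sides of \eqref{eqNat} send the maps of Lemma \ref{lemZigzag}, for $\Sigma=W_L\kappa$, to pro-isomorphisms. By \eqref{eqSpr}, the map \eqref{eqNat} is an isomorphism for $A=\delta_1$. So it is one for $A=\gamma$. \qed

\section{Parabolic Kazhdan-Laumon sheaves versus Deligne-Lusztig representations}\label{secDL}

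\subsection*{Statement.}

Write $Y=Y(J,w)$. Define $\lambda:G\to G$ and $\lambda_L:L\to L$ by
\[
\lambda(g)=g^{-1}F(g)\dot w^{-1},\qquad\lambda_L(l)=l^{-1}F_w(l).
\]
These maps are finite \'etale, and $Y=\lambda^{-1}(VV')/V$. For $A\in\DD_L(G)$ and $A'\in\DD_L(L)$, put
\[
\Tr_G(A)=\RG_c(G,\lambda^*A),\qquad\Tr_L(A')=\RG_c(L,\lambda_L^*A').
\]
We have $\lambda(gl)=l^{-1}\lambda(g)F_w(l)$. So $\Tr_G(A)$ is a complex of $(G^F,L^{F_w})$-bimodules, and $\Tr_L(A')$ is a complex of $(L^{F_w},L^{F_w})$-bimodules. The left actions do not use the equivariance of $A$ or $A'$. Note that $\Tr_L(\delta_1)=\Lambda[L^{F_w}]$. Integrating along the fibres of $G\to G/V$ identifies $\Tr_G(\cK_J)$ with the left hand side of Theorem \ref{introMain}.

\begin{thm}\label{thmMain}
If $|W_L|$ is invertible in $\Lambda$, there is a $G^F\times L^{F_w}$-equivariant isomorphism
\[
\Tr_G(\cK_J)\simeq\RG(Y,\Lambda)[r].
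\]
\end{thm}

We prove it together with the following version, which holds for all coefficients.

\begin{prop}\label{propMain}
For every $\Lambda$ there is a $G^F\times L^{F_w}$-equivariant isomorphism
\[
\Tr_G(\cS)\simeq\RG(Y,\Lambda)\otimes^{\mathbb L}_{\Lambda[L^{F_w}]}\Tr_L(\Spr)[r].
\]
\end{prop}

Let $\cR$ be the direct image of $\Lambda$ under the map $L\to L$, $l\mapsto lF_w(l)^{-1}$. Both results follow from three lemmas.

\begin{lem}\label{lemA}
We have $\cS*\cR\in\DD_*(\Omega)$.
\end{lem}

\begin{lem}\label{lemB}
There is an isomorphism of complexes of bimodules $\Tr_L(\Ind\gamma)\simeq\Tr_L(\Spr)$ which commutes with $W_L$.
\end{lem}

\begin{lem}\label{lemC}
Let $A\in\DD_L(G)$ be left $V$-equivariant and right $V'$-equivariant. Suppose that $A*\cR\in\DD_*(\Omega)$, and that $A|_\Omega\simeq I(A')$ with $A'\in\DD_L(L)$. Then, equivariantly,
\[
\Tr_G(A)\simeq\RG(Y,\Lambda)\otimes^{\mathbb L}_{\Lambda[L^{F_w}]}\Tr_L(A')[r].
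\]
\end{lem}

\begin{proof}[Proof of theorem \ref{thmMain} and proposition \ref{propMain}]
By Lemma \ref{lemA}, we may apply Lemma \ref{lemC} to $\cS$ and to its direct summand $\cK_J$. For $\cS$, Lemma \ref{lemB} then gives the proposition. For $\cK_J$ we have $A'=\Ind(\gamma)^\sgn$. By Lemma \ref{lemB} and \eqref{eqSpr}, $\Tr_L(A')\simeq\Tr_L(\delta_1)=\Lambda[L^{F_w}]$ as bimodules. This gives the theorem.
\end{proof}

\subsection*{Proof of lemmas \ref{lemA} and \ref{lemB}.}

We first show that $M=\delta_{U_L}*\cR$ lies in the triangulated category generated by finitely many complexes $\kappa*R_x^L$, with $\kappa$ a Kummer sheaf on $T$.

The sheaf $\cR$ is equivariant for the action $y\mapsto myF_w(m)^{-1}$ of $L$. So $M$ is equivariant for this action of $B_L$. Being left $U_L$-equivariant, it is also right $U_L$-equivariant. The Bruhat stratification therefore makes $M$ an iterated extension of complexes $A_x*R_x^L$ with $A_x\in\DD(T)$. Each $A_x$ becomes constant after pullback along the Lang isogeny of $(T,xF_w)$.

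The cohomology sheaves of $A_x$ thus come from modules over $T^{xF_w}$, a finite abelian group of order prime to $p$. Over our coefficient rings, every finitely presented such module lies in the triangulated category generated by the characters. This proves the claim.

Now let $A\in\DD_{B_L}(G)$ be right $U_L$-equivariant, so that $A*\cR=A*M$. The complex $\ch(A)*\cR$ is the direct image of $\tilde A*\cR$ along the proper map $\cB\times G\to G$. Consider the smooth surjection
\[
\sigma:L\times G\to\cB\times G,\qquad(m,g)\mapsto(mB_L,\,mgF_w(m)^{-1}).
\]
The equivariance of $\cR$ gives an isomorphism, functorial in $A$,
\begin{equation}\label{eqSigma}
\sigma^*(\tilde A*\cR)\simeq\Lambda\boxtimes(A*M).
\end{equation}

Take $A=\cK$. Then $A*M\in\DD_*(\Omega)$ by Lemma \ref{lemStar}, and $\sigma^{-1}(\cB\times\Omega)=L\times\Omega$. Lemma \ref{lemA} follows.

Next apply Lemma \ref{lemZigzag} to the Kummer sheaves needed to build $M$. The maps $\gamma\to E_n\leftarrow\delta_1$ become pro-isomorphisms after convolution with $M$. By \eqref{eqSigma}, they also become pro-isomorphisms under the functor $C\mapsto\Ind(C)*\cR$. The stalk of $\Ind(C)*\cR$ at $1$ is the complex underlying $\Tr_L(\Ind C)$. Hence
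\[
\Tr_L(\Ind\gamma)\longrightarrow\Tr_L(\Ind E_n)\longleftarrow\Tr_L(\Spr)
\]
are pro-isomorphisms of complexes of bimodules. They commute with $W_L$, and Lemma \ref{lemB} follows. \qed

\subsection*{Proof of lemma \ref{lemC}.}

Let $\varpi:G\to G/P$ be the projection, and put $\mathcal A=\varpi_!\lambda^*A$. For $l\in L$ and $v\in V$, the equivariance of $A$ gives
\[
A(\lambda(glv))\simeq A(\lambda(g)F_w(l)l^{-1}).
\]
Integrating over $(l,v)$, we obtain $\varpi^*\mathcal A\simeq\lambda^*(A*\cR)[-2\dim V]$. So $\mathcal A$ is a $*$-extension from $X=\lambda^{-1}(\Omega)/P$. As $G/P$ is proper,
\[
\Tr_G(A)=\RG(X,\mathcal A|_X).
\]

The map $\pi:Y\to X$ is an $L^{F_w}$-torsor. By Lang's theorem, $(y,l)\mapsto yl$ identifies $Y\times^{L^{F_w}}L$ with $\lambda^{-1}(\Omega)/V$. In these coordinates, $\pr\circ\lambda$ becomes $(y,l)\mapsto\lambda_L(l)$. The group $G^F$ acts on $y$, and $L^{F_w}$ acts on the right of $l$. The shift $[2\dim V]$ in $I$ is cancelled by integration along $V$. Therefore
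\[
\mathcal A|_X\simeq\pi_*\Lambda\otimes^{\mathbb L}_{\Lambda[L^{F_w}]}\Tr_L(A')[r].
\]
The complex $\Tr_L(A')$ is perfect as a complex of left modules, because $L^{F_w}$ acts freely on $L$. The projection formula now gives the lemma. \qed

\section{A conjecture of Bonnaf\'e and Rouquier}\label{secBR}

For $u\in\bar U$ with coordinates $(z_\alpha)_{\alpha\in\Delta}$, put
\[
h(u)=\sum_{\alpha\in\Delta}\ \sum_{1\le p^i<q_\alpha}z_\alpha^{p^i}.
\]
Then $h(u)^p-h(u)=\chi(u^{-1}F(u))$. For $u\in\bar U_L$ this also equals $\chi(u^{-1}F_w(u))$. So we may define characters
\[
\theta=\psi\circ h|_{\bar U^F},\qquad\theta_L=\psi\circ h|_{\bar U_L^{F_w}} .
\]
The group $(\prod_\Delta\Ga)^F$ is a product of finite fields, one for each $F$-orbit in $\Delta$. On each factor $h$ is the trace to $\mathbb F_p$. So $\theta$ is regular, and so is $\theta_L$. Every regular character of $\bar U^F$ arises in this way after rescaling the pinning.

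\begin{thm}\label{thmBR}
For every $\Lambda$ there are isomorphisms of complexes of right $\Lambda[L^{F_w}]$-modules
\[
e_\theta\RG(Y,\Lambda)\simeq e_{\theta_L}\Lambda[L^{F_w}][-r]\simeq e_\theta\RG_c(Y,\Lambda).
\]
\end{thm}

Let $\mathcal O$ be the ring of integers of a large enough finite extension of $\mathbb Q_\ell$. Put $\Gamma_\theta=\mathcal O[G^F]e_\theta$, and define $\Gamma_{\theta_L}$ in the same way. The proof below shows that the theorem holds over $\mathcal O$. Dualizing it gives
\[
\RHom_{\mathcal O[G^F]}(\RG_c(Y,\mathcal O),\Gamma_\theta)\simeq\Gamma_{\theta_L}[r].
\]
The left hand side is the Deligne-Lusztig restriction of $\Gamma_\theta$. So this is \cite[Conjecture 2.3]{BR}, up to the sign convention for the shift.

For $A\in\DD(G)$, let $\Wh(A)\in\DD(L)$ be the pullback of $\cW*A[-4\dim V]$ along $l\mapsto\dot w^{-1}l$. We deduce the theorem from the following lemmas.

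\begin{lem}\label{lemAv}
Let $A\in\DD_L(G)$ be left $V$-equivariant and right $V'$-equivariant. Put $\nu(l)=F_w(l)l^{-1}$. Then $e_\theta\RG_c(G\setminus\bar UP,\lambda^*A)=0$, and there is a right $L^{F_w}$-equivariant isomorphism
\[
e_\theta\Tr_G(A)\simeq\RG_c(L,\nu^*\Wh(A)).
\]
\end{lem}

\begin{lem}\label{lemWh}
For every $\Lambda$ we have $\Wh(\cS)\simeq\cW_L*\Spr$. If $\Lambda$ is a field in which $|W_L|$ is invertible, then $\Wh(\cK_J)\simeq\cW_L$.
\end{lem}

\begin{proof}[Proof of theorem \ref{thmBR}]
Apply Lemma \ref{lemAv} to the group $(L,F_w)$, with the parabolic subgroup $L$ itself. It gives $e_{\theta_L}\Tr_L(A')\simeq\RG_c(L,\nu^*(\cW_L*A'))$ for $A'\in\DD_L(L)$. Together with Lemmas \ref{lemAv} and \ref{lemWh} for $G$, this yields
\begin{align}
e_\theta\Tr_G(\cK_J)&\simeq e_{\theta_L}\Lambda[L^{F_w}]&&\text{for }\Lambda=\Qlb,\label{eqChar0}\\
e_\theta\Tr_G(\cS)&\simeq e_{\theta_L}\Tr_L(\Spr)&&\text{for every }\Lambda.\label{eqAll}
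\end{align}

\emph{The case $\Lambda=\Qlb$.} The first isomorphism follows from \eqref{eqChar0} and Theorem \ref{thmMain}. The second follows from the first for $\psi^{-1}$, by Poincar\'e duality.

\emph{Concentration for $\Lambda=\Flb$.} Put $M_c=e_\theta\RG_c(Y,\Lambda)[r]$ and $M=e_\theta\RG(Y,\Lambda)[r]$. We show that both lie in degrees $\ge0$. Poincar\'e duality exchanges them while inverting $\psi$, so it will follow that both sit in degree $0$.

Apply the vanishing in Lemma \ref{lemAv} to $A=\Lambda_{VV'}$. It shows that $M_c$ is a direct summand of $\RG_c(Y\cap\bar UP/V,\Lambda)[r]$. The set $VV'$ is closed in $G$, being an orbit of a unipotent group, and $\bar UP/V$ is affine. So $Y\cap\bar UP/V$ is smooth and affine of dimension $r$, and $M_c$ lies in degrees $\ge0$.

For $M$, we use the exact sequence of perverse sheaves $0\to\delta_1\to\Spr\to\mathcal Q\to0$ on $L$. Let $A'$ be perverse on $L$, and let $E$ be a right $L^{F_w}$-module, with associated local system $\underline E$. By Artin's theorem,
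\[
E\otimes^{\mathbb L}_{\Lambda[L^{F_w}]}\Tr_L(A')=\RG_c(L,\underline E\otimes A')
\]
lies in degrees $\ge0$. Let $n$ be the lowest degree in which $M$ has cohomology. Then $M\otimes^{\mathbb L}\Tr_L(\mathcal Q)$ lies in degrees $\ge n$. So $H^n(M)$ injects into $H^n(M\otimes^{\mathbb L}\Tr_L(\Spr))$. By Proposition \ref{propMain} and \eqref{eqAll},
\[
M\otimes^{\mathbb L}\Tr_L(\Spr)\simeq e_{\theta_L}\Tr_L(\Spr),
\]
and this lies in degrees $\geq0$. Hence $n\ge0$.

\emph{Conclusion.} The group $L^{F_w}$ acts freely on $Y$. So $e_\theta\RG_c(Y,\mathcal O)$ and $e_\theta\RG(Y,\mathcal O)$ are perfect over $\mathcal O[L^{F_w}]$. Their reductions are concentrated in degree $r$, so each is a projective module placed in that degree. A projective module is determined by its character, which we computed over $\Qlb$. This proves the theorem over $\mathcal O$, and hence over every $\Lambda$.
\end{proof}

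\subsection*{Proof of lemma \ref{lemAv}.}

We use the usual consequence of the genericity of $\chi$:
\begin{equation}\label{eqGen}
\text{if }g\notin\bar UP,\text{ then }\bar U\cap gVg^{-1}\text{ contains a subgroup mapped isomorphically to }\Ga\text{ by }\chi .
\end{equation}
To see this, reduce to $g=\dot v$ with $v\notin W_L$. Then $\dot v^{-1}B\dot v\not\subset P$. So some simple root $\alpha$ is such that $-v^{-1}\alpha$ is a root of $V$, and the image of $y_\alpha$ is the required subgroup.

Let $Z\subset G$ be locally closed and left $\bar U$-stable. Pull $\lambda^*A$ back along the affine space bundle $\bar U\times Z\to Z$, $(u,g)\mapsto ug$. Then push forward along the Lang map in the variable $u$. The $\theta$-isotypic part of the Lang covering of $\bar U$ is $\Lpsi(\chi)^{-1}$. Hence
\[
e_\theta\RG_c(Z,\lambda^*A)\simeq\RG_c\big(\bar U\times Z,\ \cW(u^{-1})\otimes A(g^{-1}uF(g)\dot w^{-1})\big).
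\]
For $g\notin\bar UP$, the second factor is invariant under left translation of $u$ by $\bar U\cap gVg^{-1}$. By \eqref{eqGen}, the integral over $u$ vanishes. This proves the first assertion, and allows us to take $Z=\bar UP$.

Write $g=\bar vlv$, with $l\in L$, $v\in V$, and $\bar v$ in the opposite unipotent radical. Substitute $u=\bar vu'F(\bar v)^{-1}$. The sheaf $\Lpsi(\chi(\bar v^{-1}F(\bar v)))$ is canonically trivial, so the integrand becomes
\[
\cW(u'^{-1})\otimes A(l^{-1}u'\dot w^{-1}F_w(l))\simeq\cW(u'^{-1})\otimes A(u'\dot w^{-1}\nu(l)).
\]
The last isomorphism is the equivariance of $A$. It turns the right action of $L^{F_w}$ into the action by deck transformations of $\nu$. Integrating over $\bar v$ and $v$ gives the shift $[-4\dim V]$. Integrating over $u'$ gives $\cW*A$. \qed

\subsection*{Proof of lemma \ref{lemWh}.}

We have $\Wh(A*A')=\Wh(A)*A'$ for $A'\in\DD(L)$, and $\Wh(\cW_L*A)=\Wh(A)$. Lemma \ref{lemRank1}(3) gives $\cW*K_w\simeq\cW*\delta_U$. Since $\dot w$ matches the pinnings of $F(L)$ and $L$, it follows that
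\begin{equation}\label{eqWhK}
\Wh(\cK)\simeq\cW_L*\delta_{U_L}.
\end{equation}

Let $A\in\DD_{B_L}(G)$ be $U_L$-equivariant on both sides. We claim that
\begin{equation}\label{eqWhch}
\cW_L*\ch(A)\simeq\cW_L*A*\cW_L[-2N].
\end{equation}
The complex $\ch(A)$ commutes with $\DD(L)$, so the left hand side is $\cW_L*\ch(A)*\cW_L$. By \eqref{eqGen} for $L$, the family $\cW_L*\tilde A*\cW_L$ vanishes off the open $\bar U_L$-orbit of $\cB$. On this orbit, which is an affine space of dimension $N$, the family is constant with fibre $\cW_L*A*\cW_L$. This proves the claim.

Apply \eqref{eqWhch} to $\cK$ and to $\delta_{U_L}$. With \eqref{eqWhK}, this gives
\[
\Wh(\cS)\simeq\cW_L*\delta_{U_L}*\cW_L[-2N]\simeq\cW_L*\Spr .
\]
This is the first assertion. For the second we need one more lemma. Put $\mathcal M=\cW_L*\Spr$ and $\mathbf 1=\cW_L*\delta_{U_L}$.

\begin{lem}\label{lemOne}
If $\Lambda$ is a field, then $\dim\Hom(\mathbf 1,\mathcal M*\delta_{U_L})\le1$.
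\end{lem}

\begin{proof}
The statement concerns only $L$, so we drop it from the notation. By Lemma \ref{lemMackey}, it suffices to show that $\Hom(\mathbf1,\cW*R_x*R'_x)=0$ for $x\ne1$. The functor $A\mapsto\cW*A*\delta_U$ is fully faithful on $\DD(T)$.

Put $Q_\beta=\gamma^+_{-\beta}*\gamma^-_\beta$. We claim that $\cW*R_x*R'_x\simeq\cW*Q_x*\delta_U$, where $Q_x=Q_{\beta_1}*\cdots*Q_{\beta_m}$ for certain roots $\beta_i$ and $m=\ell(x)$. Write $x=s_\alpha x'$ with $x'<x$. The complex $R_{x'}*R'_{x'}$ commutes with $\DD(T)$. So Lemma \ref{lemRank1}(3) and induction give
\[
\cW*R_x*R_x'\simeq\cW*Q_{x'}*R'_{s_\alpha}*\gamma^-_\alpha\simeq\cW*Q_\alpha*s_\alpha(Q_{x'})*\delta_U .
\]
This proves the claim. It remains to see that $\Hom(\delta_1,Q_x)=0$ when $m\geq1$.

We have $Q_\beta=\beta^\vee_!Q$, where $Q$ is the integral of $\Lpsi(y(1-z))[2]$ over $y\in\Gm$. Comparing with the integral over $y\in\A^1$ gives a triangle
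\[
\Lambda_\beta[1]\to Q_\beta\xrightarrow{\ \phi_\beta\ }\delta_1 .
\]
By the K\"unneth formula, $\RG_c(T,Q_\beta)$ is a line in degree $0$. The line $H^0_c(T,\Lambda_\beta[1])$ injects into it. Hence $\RG_c(\phi_\beta)=0$.

Let $\phi:Q_x\to\delta_1$ be the convolution of the $\phi_{\beta_i}$. Its fibre is an iterated extension of the complexes $\Lambda_{\beta_i}[1]*Q_{\beta_{i+1}}*\cdots*Q_{\beta_m}$. Each of them is perverse, by Lemma \ref{lemExact}, and equivariant for translation by $\beta_i^\vee$. So none of them receives a nonzero map from $\delta_1$. A nonzero map $\delta_1\to Q_x$ would therefore split $\phi$, up to a scalar. This is impossible because $\RG_c(\phi)=0$.
\end{proof}

Now assume that $\Lambda$ is a field in which $|W_L|$ is invertible. The complex $\Wh(\cK_J)$ is a direct summand of $\Wh(\cS)\simeq\mathcal M$. By \eqref{eqSpr}, so is $\cW_L$. Let $\iota_1:\Wh(\cK_J)\to\mathcal M$ and $\iota_2:\cW_L\to\mathcal M$ be the inclusions, and let $\pi_2$ be a retraction of $\iota_2$.

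By Proposition \ref{propHoro} and \eqref{eqWhK}, both summands become $\mathbf1$ after convolution with $\delta_{U_L}$. The maps $\iota_1*\delta_{U_L}$ and $\iota_2*\delta_{U_L}$ are split injections, hence nonzero. By Lemma \ref{lemOne} they are proportional. So the cone $C$ of $\pi_2\iota_1$ satisfies $C*\delta_{U_L}=0$.

We also have $C*\cW_L\simeq C$, since the same holds for direct summands of $\mathcal M$. By \eqref{eqWhch},
\[
C*\Spr\simeq C*\delta_{U_L}*\cW_L[-2N]=0 .
\]
By \eqref{eqSpr}, $C$ is a direct summand of $C*\Spr$. Hence $C=0$ and $\Wh(\cK_J)\simeq\cW_L$. \qed

\end{document}
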